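\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\weak}{\rightharpoonup}

\title[Scalar and entropy lower bounds without smallness]{Epsilon regularity under scalar curvature and entropy lower bounds without smallness}
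\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a regularity theorem, in every dimension $n\geq3$, for manifolds whose scalar curvature and Perelman entropy are bounded below by arbitrary constants. A closed spin manifold with such bounds and bounded volume splits into almost Euclidean balls of a definite size and a thin part that is negligible as a current. For linearly locally contractible manifolds with upper bounds on the volumes of balls, no spin or entropy hypothesis is needed, and the irregular set has positive codimension. We also show that spectral limits of uniformly bi-Lipschitz metrics with scalar curvature bounded below are Riemannian, with convergence of volume.
\end{abstract}

\maketitle

\section{Introduction}

The theory of noncollapsed manifolds with Ricci curvature bounded below \cite{Col97,CC97} rests on two facts. A ball with almost Euclidean volume is close to a Euclidean ball. Moreover, under an \emph{arbitrary} noncollapsing bound, most points lie in such balls of a definite size. The second fact turns the first into a structure theory.

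For scalar curvature $R_g$, noncollapsing is measured by Perelman's entropy $\nu$, and the first fact has an analogue due to Lee, Naber and Neumayer \cite{LNN23} and Neumayer \cite{Neu22}; see also \cite{Wan20}.

\begin{theorem}[\cite{LNN23,Neu22}]\label{thm: known}
Given $n$, $\e>0$ and $p<\infty$, there is $\delta>0$ with the following property. If a closed $n$-manifold has $R_g\geq-\delta$ and $\nu(g,2)\geq-\delta$, then every point is the center of a chart onto the unit ball in which $g$ is $\e$-close to $g_{euc}$ in $L^p$. If also $\vol(B(x,r))\leq(1+\delta)\omega_nr^n$ for all $x$ and $r\leq2$, then unit geodesic balls are $\e$-close to Euclidean balls in the Gromov--Hausdorff sense.
\end{theorem}

The smallness of $\delta$ is essential to the proof, since it makes the Ricci flow exist for a definite time. This paper concerns the second fact, that is, the structure of manifolds with
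\begin{equation}\label{eqn: hyp}
R_g\geq-A,\qquad \nu(g,2)\geq-A
\end{equation}
for a constant $A$ that may be large.

Here a new phenomenon appears. Give the connected sum of $n\geq 3$ copies of $S^1\times S^{n-1}$ a metric of positive scalar curvature \cite{GL80}. Let $M_k$ be its $(\Z/k)^n$-cover, with lengths divided by $k$. The $\Z^n$-cover satisfies the Euclidean Sobolev inequality \cite{Kan85}. Cutting off periodic functions gives a uniform Sobolev inequality on $M_k$, and Jensen's inequality then gives \eqref{eqn: hyp}. The $M_k$ are spin, and their balls of radius $r\leq1$ have volume comparable to $r^n$. Yet $R\geq ck^2$, and $M_k$ resembles a thickened graph at every point.

So any structure theorem must allow a thin part. We show that the thin part is invisible to integration of Lipschitz forms, and that everything else is almost Euclidean at a definite scale, in the following sense. We write $B_\rho$ for the ball of radius $\rho$ about $0\in\R^n$.

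\begin{definition}\label{def: ball}
An open set $U\subset M$ is an \emph{$\e$-Euclidean ball of radius $r$} if $U=\{\chi>\frac12\}\cap\{|u|<r\}$ for Lipschitz maps $\chi:M\to[0,1]$ and $u:M\to\R^n$ with the following properties. Rescale $g$ and $u$ so that $r=1$, and put $\Om=\{\chi>0\}\cap\{|u|<2\}$. Then:
\begin{enumerate}
\item[(E1)] $\int_\Om\big(|u^*g_{euc}-g|+\min\{1,|R_g|\}\big)\leq\e$.
\item[(E2)] $u_*(\vol|_\Om)$ is within $\e$ of Lebesgue measure on $B_2$ in total variation.
\item[(E3)] $|\int\la\na u,\na\varphi\ra|\leq\e(\|\na\varphi\|_{L^2}+\|\varphi\|_{L^\infty})$ for all Lipschitz $\varphi$ vanishing outside $\Om$.
\item[(E4)] $\vol(\Om\cap\{\chi<1\})+\int_\Om|\na\chi|^2\leq\e$.
\end{enumerate}
We say that an open set $O$ \emph{contains} this ball if $\supp\chi\subset O$.
\end{definition}

Thus $u$ is almost harmonic and almost isometric. By (E1), (E2) and the area formula, it is injective outside a set of volume $C\sqrt\e$. Condition (E4) says that, apart from the sphere $\{|u|=1\}$, the ball meets the rest of $M$ only along a set of small capacity. Our epsilon regularity theorem is the following.

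\begin{theorem}\label{thm: main}
Fix $n\geq3$, $A\geq1$ and $\e\in(0,1)$. There is $\rho=\rho(n,A,\e)>0$ with the following property. Let $(M,g)$ be a closed spin $n$-manifold satisfying \eqref{eqn: hyp}. Let $\phi:M\to[-1,1]$ be Lipschitz, let $f:M\to\R^n$ be $1$-Lipschitz, and put $O=\{\phi\neq0\}$. If
\begin{equation}\label{eqn: current}
\vol(O)+\sup_O|f|+\int|\na\phi|^2\leq A,\qquad
\Big|\int\phi\,df^1\wedge\dots\wedge df^n\Big|\geq\frac1A,
\end{equation}
then $O$ contains an $\e$-Euclidean ball of radius $r\in[\rho,\e]$.
\end{theorem}

For instance, the theorem applies to any region of bounded volume with a proper $1$-Lipschitz map of nonzero degree to $B_1$: take $\phi=1-|f|$ on the region. No quantity is assumed to be close to its Euclidean value. Iterating Theorem~\ref{thm: main} gives a thick--thin decomposition.

\begin{theorem}\label{thm: decomposition}
Fix $n\geq3$, $A\geq1$ and $\e\in(0,1)$. There is $\rho=\rho(n,A,\e)>0$ such that every closed spin $n$-manifold with \eqref{eqn: hyp} and $\vol(M)\leq A$ is a disjoint union
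\[
M=U_1\sqcup\dots\sqcup U_N\sqcup Z .
\]
Here each $U_j$ is an $\e$-Euclidean ball of radius in $[\rho,\e]$, and
\begin{equation}\label{eqn: thin}
\Big|\int_Z\pi^0\,d\pi^1\wedge\dots\wedge d\pi^n\Big|\leq\e
\end{equation}
for all $1$-Lipschitz functions $\pi^0,\dots,\pi^n$ on $M$ with $|\pi^0|\leq1$.
\end{theorem}

In the examples $M_k$ one has $Z=M_k$ for small $\e$ and large $k$. A bound on the local topology excludes this behavior. Call a geodesic ball $B=B(x,r)$ \emph{$\e$-regular} if there is a harmonic map $v:B\to\R^n$ with
\[
\fint_B\big(|v^*g_{euc}-g|+\min\{1,r^2|R_g|\}\big)\leq\e .
\]
The first term is the one controlled for the splitting maps of Cheeger and Colding.

\begin{theorem}\label{thm: LLC}
Fix $n\geq3$, $A\geq1$ and $\e\in(0,1)$. There are $C,\alpha>0$, depending only on $n,A,\e$, with the following property. Let $(M,g)$ be a closed oriented $n$-manifold of diameter $1$ with $R_g\geq-A$. Suppose that $\vol(B(x,r))\leq Ar^n$ for all $x$ and $r$, and that $B(x,r)$ is contractible in $B(x,Ar)$ for $r<1/A$. Let $S_r$ be the set of points lying in no $\e$-regular ball of radius at least $r$. Then
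\[
\vol\{x: d(x,S_r)<r\}\leq Cr^\alpha\qquad\text{for all }r\in(0,1).
\]
\end{theorem}

Finally, we identify the limits of metrics with a fixed, arbitrarily large, bi-Lipschitz constant.

\begin{theorem}\label{thm: limit}
Let $(M,g_0)$ be a closed manifold of dimension $n\geq3$. Let $g_i$ be smooth metrics with $A^{-1}g_0\leq g_i\leq Ag_0$ and $R_{g_i}\geq-A$. Then there is a measurable Riemannian metric $g_\infty$, uniformly equivalent to $g_0$, such that along a subsequence:
\begin{enumerate}
\item the Dirichlet energies of $g_i$ $\Gamma$-converge in $L^2$ to that of $g_\infty$;
\item $d\vol_{g_i}\weak d\vol_{g_\infty}$.
\end{enumerate}
In particular, the eigenvalues of $\Delta_{g_i}$ converge to those of $\Delta_{g_\infty}$.
\end{theorem}

The point is that one metric accounts for both limits, as in Colding's volume convergence theorem. This fails without the curvature bound. For $g_i=v(ix)^{4/(n-2)}g_{euc}$ on the torus, with $v>0$ periodic and nonconstant, Jensen's inequality shows that the limit volume exceeds the volume of the metric determined by (1).

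We add some remarks on context and on the proof.
\begin{enumerate}
\item Compactness and regularity under scalar curvature lower bounds are central in the programs of Gromov \cite{Gro14} and Sormani \cite{Sor23}. Stability theorems such as \cite{DS25,WZ26,BX26} assume that a rigid inequality is almost attained. The results of \cite{MY26} allow large bi-Lipschitz constants in dimension three, but assume convergence in measure to a smooth metric. Rectifiability of limits of locally contractible manifolds needs no curvature bound \cite{SW10}. What the curvature bound contributes here is that the metric cannot oscillate below a definite scale.

\item Our theorems do not contain Theorem~\ref{thm: known}. They give $L^1$ control on most of the thick part, rather than diffeomorphic charts at every point, and the constants come from a compactness argument. We do not know whether the entropy or spin hypothesis can be removed from Theorems~\ref{thm: main} and \ref{thm: decomposition}.

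\item The proof does not use the Ricci flow. We blow up and isolate a sheet of $M$ over $\R^n$ that has nonzero degree and least volume density. The sheet carries almost harmonic coordinates $u$, which we normalize so that $du$ is orthonormal \emph{on average}. The Dirac operator with potential $u$ has an almost zero mode. By the Lichnerowicz formula, the ground state energy $n$ of the harmonic oscillator is then at most the average sum of the singular values of $du$. That average is at most $n$, with equality only if $du$ is orthonormal \emph{pointwise}.

\item Several ingredients are borrowed. Dirac operators with potentials go back to \cite{Cal78,Wit82}; see \cite{CZ24} for their use in scalar curvature, and \cite{VW84} for the production of small eigenvalues by spectral flow. The harmonic approximation is modeled on \cite{Che99}. Coframes built from spinors appear in stability problems, for instance in \cite{BX26}. Discarding small sets is in the spirit of \cite{DS25}.
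\end{enumerate}

\section{Preliminaries}\label{sec: prelim}

Throughout, $n\geq3$ and $2^*=2n/(n-2)$. Integrals over $M$ are taken with respect to volume, and $\|\cdot\|$ is the $L^2$ norm. Weak convergence of measures is tested on compactly supported functions.

Perelman's $\nu(g,\tau)$ \cite{Per02} is the infimum of
\[
\int\big(t(4|\na\varphi|^2+R_g\varphi^2)-\varphi^2\log\varphi^2\big)-\frac n2\log(4\pi t)-n
\]
over $t\in(0,\tau)$ and $\|\varphi\|=1$. We use it only through the following known consequence of \eqref{eqn: hyp}; see \cite{Ye15,Zha11}. After increasing $A$ by an amount depending on $n$ and $A$,
\begin{equation}\label{eqn: sobolev}
\|\varphi\|_{L^{2^*}}^2\leq A\int\big(|\na\varphi|^2+(\tfrac14R_g+A)\varphi^2\big).
\end{equation}
For the metric $r^{-2}g$ with $r\leq1$, the same inequality holds with the last $A$ replaced by $Ar^2$.

Let $M$ be closed and oriented and let $f:M\to\R^n$ be Lipschitz. Write $df^1\wedge\dots\wedge df^n=J\,d\vol$. For a Lipschitz function $\zeta$, put $N[\zeta](y)=\sum_{f(x)=y}\zeta(x)\operatorname{sgn}J(x)$. The area formula and Stokes' theorem give
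\begin{equation}\label{eqn: BV}
N[\zeta]\,dy=f_*(\zeta J\vol),\qquad|\na N[\zeta]|\leq Cf_*(|\na\zeta|\vol)
\end{equation}
as measures, where $C$ depends on $n$ and the Lipschitz constant of $f$.

Now let $M$ be closed and spin. Choose $2n+1$ anticommuting Hermitian involutions of $\mathbb C^{2^n}$. The first $n$, multiplied by $\sqrt{-1}$, make $\mathbb C^{2^n}$ a Clifford module. The associated bundle has Clifford multiplication $c$ and a Dirac operator $D$ with $D^2=\na^*\na+R_g/4$. The remaining involutions define parallel endomorphisms $\sigma_1,\dots,\sigma_{n+1}$ that anticommute with $c$. For a Lipschitz map $H:M\to\R^{n+1}$, put $\sigma(H)=\sum H^a\sigma_a$ and $D_H=D+\sigma(H)$. This operator is self-adjoint, its eigensections are $C^1$, and
\begin{equation}\label{eqn: square}
D_H^2=\na^*\na+\tfrac14R_g+|H|^2+\sum_ac(\na H^a)\sigma_a .
\end{equation}

\begin{lemma}\label{lem: weitzenbock}
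Let $H=(h,k+p)$, where $h:M\to\R^n$ and $k,p:M\to\R$ are Lipschitz and $kp\geq0$. Put $P=\frac14R_g+p^2-|\na p|$, and let $\lambda_1\leq\dots\leq\lambda_n$ be the singular values of $dh$. There is a measurable field of complex lines $\ell$, depending only on $h$, such that
\begin{equation}\label{eqn: weitzenbock}
\|D_H\psi\|^2\geq\int|\na\psi|^2+\Big(P+|h|^2+k^2-|\na k|-\sum_a\lambda_a\Big)|\psi|^2+2\lambda_1|\psi^\perp|^2,
\end{equation}
where $\psi^\perp$ is the component of $\psi$ orthogonal to $\ell$. Moreover, there are linear isometries $\OO:T_xM\to\R^n$ with $|dh-\OO|^2=\sum(\lambda_a-1)^2$ such that the one-forms $\alpha^a=-\la c(\cdot)\sigma_a\psi,\psi\ra$, $a\leq n$, satisfy
\begin{equation}\label{eqn: bilinear}
\big|\alpha-|\psi|^2\OO\big|\leq C|\psi||\psi^\perp| .
\end{equation}
\end{lemma}

\begin{proof}
Choose orthonormal bases with $dh(e_b)=\lambda_bv_b$, and put $\OO(e_b)=v_b$. Then $\sum_{a\leq n}c(\na h^a)\sigma_a=\sum_b\lambda_bT_b$, where $T_b=c(e_b)\sigma(v_b)$. The $T_b$ are commuting Hermitian involutions. Since $c(e_b)$ anticommutes with $T_b$ and commutes with the others, the $2^n$ joint eigenspaces have equal dimension and so are lines. Let $\ell$ be the one on which all $T_b=-1$. Then \eqref{eqn: weitzenbock} follows from \eqref{eqn: square}.

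For $b'\neq b$, the operator $c(e_b)\sigma(v_{b'})$ anticommutes with $T_b$, so its expectation on $\ell$ vanishes. Thus $\alpha=|\psi|^2\OO$ when $\psi\in\ell$, which gives \eqref{eqn: bilinear}.
\end{proof}

Call $H$ \emph{large} if $|H|^2-\sum_a|\na H^a|-\frac14|R_g|$ has positive essential infimum. Then $D_H$ is invertible by \eqref{eqn: square}, and $H/|H|:M\to S^n$ has a degree $\deg H$. The next lemma is a form of the Callias index theorem \cite{Cal78,Ang93}.

\begin{lemma}\label{lem: flow}
If $H$ and $H'$ are large, the spectral flow from $D_H$ to $D_{H'}$ along any path of potentials is $\pm(\deg H-\deg H')$.
\end{lemma}

\begin{proof}
The space of potentials is convex, so the path is irrelevant. Largeness survives mollification and multiplication by $m\geq1$. Take a smooth path $H_s$, constant for $|s|\geq1$, such that $(x,s)\mapsto H_s(x)$ has nondegenerate zeros. Their signed count is $\pm(\deg H-\deg H')$.

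The spectral flow of $D_{mH_s}$ is, up to sign, the index of $\partial_s+D_{mH_s}$ on $M\times\R$ \cite{RS95}. This is a Dirac operator with a Clifford potential, and it is invertible at infinity. As $m\to\infty$ its index localizes at the zeros of the potential \cite{Wit82,PR06}. The graded module has rank $2^{n+1}$, so the local model is the Witten deformation of the de Rham operator on $\R^{n+1}$. Each zero therefore contributes the sign of its Jacobian.
\end{proof}

We also need Allard's strong constancy lemma \cite{All86}, whose proof we recall.

\begin{lemma}\label{lem: allard}
Let $\nu_i\geq0$, $Y_i$ and $b_i$ be measures supported in a fixed ball of $\R^n$, with $\na\nu_i=\dv Y_i+b_i$. Suppose that $|Y_i|(\R^n)\to0$, $|b_i|(\R^n)\leq C$ and $\nu_i\weak\beta\,dy$. Then $\nu_i\to\beta\,dy$ in total variation.
\end{lemma}

\begin{proof}
After mollifying, write $\nu_i=\Delta^{-1}\dv\dv Y_i+\Delta^{-1}\dv b_i$. The second term is precompact in $L^1_{loc}$. The first tends to zero as a distribution, and also in measure by the weak $L^1$ Calder\'on--Zygmund estimate. Since $\nu_i\geq0$, the negative part of the first term is dominated by the absolute value of the second, so it tends to zero in $L^1_{loc}$. Hence the whole first term does too.
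\end{proof}

\section{Epsilon regularity}

We prove the following local form of Theorem~\ref{thm: main}.

\begin{theorem}\label{thm: local}
Theorem~\ref{thm: main} remains true for closed oriented $M$ if the spin hypothesis and \eqref{eqn: hyp} are replaced by the following: the $1/A$-neighborhood of $O$ is spin and has $R_g\geq-A$, and \eqref{eqn: sobolev} holds for functions supported in $O$.
\end{theorem}

After increasing $A$, we may assume that $M$ is spin, that $f$ is smooth, and that there is a Lipschitz function $p\geq0$ with
\begin{equation}\label{eqn: P}
p=0\ \text{ on }O,\qquad P=\tfrac14R_g+p^2-|\na p|\geq-A\ \text{ on }M.
\end{equation}
Indeed, let $t=d(\cdot,O)$ and $a=1/(2A)$. Replace $M$ by the double of a smooth domain lying between $\{t\leq a\}$ and $\{t<2a\}$, with any smooth metric that agrees with $g$ on the first copy. Let $p=\min\{p_0,\frac\pi{2a}\tan\frac{\pi t}{2a}\}$ on $\{t<a\}$ and $p=p_0$ elsewhere, with $p_0$ a large constant. Finally multiply $f$ by $(1-t/a)_+$, mollify it, and divide it by a constant.

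The proof is by contradiction and concerns sequences of the following kind. We often suppress the index $i$, and we pass to subsequences freely.

\begin{definition}
A \emph{cell} is a sequence $(M_i,g_i,O_i,p_i,f_i,\chi_i)$. Here $M_i$ is closed and spin, $O_i$ is open, $p_i\geq0$ is Lipschitz and vanishes on $O_i$, $f_i:M_i\to\R^n$ is smooth and $1$-Lipschitz, and $\chi_i:M_i\to[0,1]$ is Lipschitz with support in $O_i$. With $\E(\varphi)=\int|\na\varphi|^2+(P+1)\varphi^2$, we require:
\begin{enumerate}
\item[(C1)] $P\geq-o(1)$, and $\|\varphi\|_{L^{2^*}}^2\leq C\E(\varphi)$ for $\varphi$ supported in $O$.
\item[(C2)] $\int_{\{|f|<\rho\}}\big(|\na\chi|^2+1_{\{0<\chi<1\}}\big)\to0$ for every $\rho$.
\item[(C3)] $f_*(\chi\vol)\weak\theta\,dy$ and $f_*(\chi J\vol)\weak q\,dy$ for constants $\theta<\infty$ and $q\neq0$.
\end{enumerate}
The cell is \emph{connected} if, for all Lipschitz $\varphi_i:M_i\to[-1,1]$ with bounded Dirichlet energy, every subsequential limit of $(f,\varphi)_*(\chi\vol)$ is concentrated on the graph of a function on $\R^n$.

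\emph{Harmonic coordinates} on the cell are Lipschitz maps $u_i:M_i\to\R^n$ such that:
\begin{enumerate}
\item[(H1)] $\sup|u-f|\to0$, and $\|\varphi\,du\|\leq C\|\varphi\|+o(1)\|\na\varphi\|$ uniformly over Lipschitz $\varphi$.
\item[(H2)] $\Delta u=\dv X+b$ when tested with Lipschitz functions vanishing on $\{\chi=0\}$, where $\int_{\{\chi>0,\,|f|<\rho\}}(|X|^2+|b|)\to0$ for every $\rho$.
\item[(H3)] $f_*(\chi^2\la\na u^a,\na u^b\ra\vol)\weak\theta Q^{ab}\,dy$ for a constant matrix $Q$.
\end{enumerate}
\end{definition}

By \eqref{eqn: BV} and (C2), $N[\chi]\to q$ in $L^1_{loc}$. The function $N[\chi]$ is integer valued outside $f(\{0<\chi<1\})$, whose measure tends to zero locally. Hence $q\in\Z$ and $\theta\geq|q|\geq1$.

Suppose that Theorem~\ref{thm: local} fails. Then there are $(M_i,g_i,p_i,f_i,\phi_i)$ satisfying its hypotheses and \eqref{eqn: P}, such that $O_i$ contains no $\e$-Euclidean ball of radius in $[1/i,\e]$. To \emph{zoom} at $y\in\R^n$ by $r$ is to replace $(g,p,f)$ by $(r^{-2}g,rp,(f-y)/r)$. A cell is \emph{derived} if it arises from a subsequence of these counterexamples by zooming at points $y_i$ by factors $r_i\to0$ with $ir_i\to\infty$, and choosing cutoffs $\chi_i$. Such zooms satisfy (C1). The following two propositions give the desired contradiction.

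\begin{proposition}\label{prop: existence}
There is a derived cell that is connected and has harmonic coordinates.
\end{proposition}

\begin{proposition}\label{prop: rigidity}
A connected cell with harmonic coordinates has $|q|=1$ and $\theta\sqrt{\det Q}=1$. For each $\e>0$ and infinitely many $i$, the set $O_i$ contains an $\e$-Euclidean ball of radius $1$.
\end{proposition}

We prove Proposition~\ref{prop: existence} in section~\ref{ss: existence}, and Proposition~\ref{prop: rigidity} in sections~\ref{ss: energy}--\ref{ss: conclusion}.

\subsection{A cell of least density}\label{ss: existence}

\begin{proof}[Proof of Proposition~\ref{prop: existence}]
\emph{Step 1: Constructing cells.} Consider one of two situations.
\begin{enumerate}
\item[(a)] The original sequence, with $\chi=1_O$ and $\varphi=\phi$.
\item[(b)] A derived cell, with Lipschitz functions $\varphi:M\to[-1,1]$ of bounded Dirichlet energy.
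\end{enumerate}
Pass to a subsequence along which
\[
(f,\varphi)_*(\chi\vol)\weak\mu,\qquad(f,\varphi)_*(\chi J\vol)\weak\mu',\qquad f_*(|\na\varphi|^2\vol)\weak e .
\]
Note that $|\mu'|\leq\mu$. Apply Lebesgue differentiation to a countable dense set of test functions on $[-1,1]$. For almost every $y\in\R^n$ we find that $e(y+B_r)=O(r^n)$, and that the blow-ups of $\mu$ and $\mu'$ at $y$ in the first factor converge to products of Lebesgue measure with finite measures $\mu_y$ and $\mu'_y$ on $[-1,1]$.

Fix such a $y$. Let $I=(a,1]$ or $I=[-1,a)$, where $a$ is not an atom of $\mu_y$, and in case (a) assume $0\notin\bar I$. We claim:
\begin{equation}\label{eqn: subcell}
\text{if $\mu'_y(I)\neq0$, there is a derived cell with $\theta=\mu_y(I)$ and $q=\mu'_y(I)$.}
\end{equation}
Let $\beta_k:[-1,1]\to[0,1]$ be $k$-Lipschitz, vanish outside $I$, and equal $1$ at points of $I$ at distance at least $1/k$ from $a$. Zoom at $y$ by $r$ and use the cutoff $\chi\beta_k(\varphi)$. As $i\to\infty$, its energy on $\{|f|<\rho\}$ is at most $Ck^2\rho^nr^2+o(1)$ for small $r$. Letting $i\to\infty$, then $r\to0$, then $k\to\infty$, we obtain the limits required in (C2) and (C3). A diagonal sequence, with $i$ chosen large after $r$, proves \eqref{eqn: subcell}.

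\emph{Step 2: A derived cell exists.} In case (a), the functions $N[\phi]$ are supported in $\bar B_A$ and bounded in $BV$ by \eqref{eqn: BV}. They subconverge in $L^1$ to a function with nonzero integral, by \eqref{eqn: current}. This function is $\int t\,d\mu_y'(t)$. At a point $y$ where it is nonzero, the layer cake formula gives an interval $I$ to which \eqref{eqn: subcell} applies.

\emph{Step 3: Least density.} Let $\theta_*\geq1$ be the infimum of $\theta$ over derived cells. Along a minimizing sequence the integers $q$ are bounded, so we may take them constant. A diagonal sequence is then a derived cell with $\theta=\theta_*$.

Every such cell is connected. Otherwise, in case (b), some $\mu_y$ has total mass $\theta_*$, is not concentrated at a point, and has $\mu'_y([-1,1])=q$. Choose a non-atom $a$ with $\mu_y$-mass on both sides. One side $I$ has $\mu'_y(I)\neq0$, and \eqref{eqn: subcell} gives a derived cell with $\theta<\theta_*$.

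\emph{Step 4: Harmonic coordinates.} Fix a derived cell with $\theta=\theta_*$. Let $\zeta:M\to[0,1]$ be smooth, equal to $1$ on $\{\chi\geq\frac12,|f|\leq1\}$, and supported in $\{\chi>0,|f|<2\}$. The volume of $\supp\zeta$ is bounded. For $\tau>0$, let $v_\tau$ minimize $\int|dv|^2$ subject to $|v^a-f^a|\leq\tau\zeta$ for each $a$.

This is an obstacle problem with smooth obstacles, so $\Delta v_\tau$ is bounded and $v_\tau$ is $C^1$ \cite{Tro87}. Each component is harmonic off the obstacles, subharmonic on the upper one, and superharmonic on the lower one. Thus
\[
(v^a_\tau-f^a)\Delta v^a_\tau=\tau\zeta|\Delta v^a_\tau|\quad\text{a.e.}
\]
Integrating this against $\varphi^2$ and against $1$ gives
\begin{equation}\label{eqn: obstacle}
\|\varphi\na v^a_\tau\|\leq\|\varphi\|+2\tau\|\na\varphi\|,\qquad\tau\int\zeta|\Delta v^a_\tau|\leq\vol(\supp\zeta).
\end{equation}
The function $e_i(\tau)=\int|dv_\tau|^2-|df|^2$ is nonincreasing in $\tau$ and uniformly bounded. By the variational inequality,
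\[
\|d(v_\tau-v_{\tau'})\|^2\leq e_i(\tau)-e_i(\tau')\qquad\text{for }\tau<\tau'.
\]
We may assume that $e_i(1/j)$ converges for each $j$, with limits increasing to $e_0$ as $j\to\infty$. Choose $\tau_i\to0$ so slowly that $e_i(\tau_i)\to e_0$, and put $u=v_{\tau_i}$. Choose numbers $t_k>0$, independent of $i$, with $\limsup_i\|d(u-v_{t_k})\|^2\leq2^{-k}$.

Put $\chi'=(2\chi-1)_+$. Along a subsequence, for every $k$, the push-forwards under $f$ of
\[
|d(u-v_{t_k})|^2\vol,\qquad\zeta|\Delta v_{t_k}|\vol,\qquad\chi'^2\la\na u^a,\na u^b\ra\vol
\]
converge weakly, by \eqref{eqn: obstacle}. The densities of the first limits are summable in $k$ almost everywhere. Choose $y\in B_1$ at which they tend to zero as $k\to\infty$, and which is a Lebesgue point of all these limit measures.

Zoom at $y$ by $r$, rescale $u$ and $v_{t_k}$ as we rescale $f$, and use the cutoff $\chi'$. Gradients are unchanged and Laplacians are multiplied by $r$. Put $X=\na(u-v_{t_k})$ and $b=\Delta v_{t_k}$. Letting $i\to\infty$, then $r\to0$, then $k\to\infty$ gives the limits in (H2) and (H3). Take a diagonal sequence that also has $\tau_i/r\to0$, so that \eqref{eqn: obstacle} gives (H1). The resulting cell is derived and has $\theta=\theta_*$, so it is connected.
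\end{proof}

\subsection{Cutoffs and the Dirichlet energy}\label{ss: energy}

Fix a connected cell with harmonic coordinates. We first improve the cutoff, so that its gradient is small as a quadratic form.

\begin{lemma}\label{lem: cutoff}
We may assume that there are compact sets $\CC_i$ and Lipschitz functions $\chi^+_i:M_i\to[0,1]$ supported in $O_i$ with these properties. Outside $\CC$, the function $\chi$ is locally constant with values in $\{0,1\}$. We have $\chi^+=1$ on $\CC\cup\supp\chi$, and $\vol(\CC\cap\{|f|<\rho\})\to0$ for every $\rho$. Finally, for some $L_i\to\infty$ and all Lipschitz $\varphi$,
\begin{equation}\label{eqn: form}
\int(|\na\chi|^2+|\na\chi^+|^2)\varphi^2\leq CL^{-2}\E(\varphi).
\end{equation}
\end{lemma}

\begin{proof}
Multiply $\chi$ by $\min\{1,(\rho_i-|f|)_+\}$. If $\rho_i\to\infty$ slowly enough, (C2) and (C3) give
\[
\e_i:=\int e^{-|f|}\big(|\na\chi|^2+1_{\{0<\chi<1\}}\big)\to0 .
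\]
Choose a smooth open set $W$ with $\{\chi\geq\frac12\}\subset W\Subset\{\chi>0\}$. Solve $\Delta w=w$ in $W$ with $w=1$ on $M\setminus W$. Then $0\leq w\leq1$, and $\Delta w\leq w$ weakly on $M$. Let $w_0=\min\{1,2-2\chi\}$ and test the equation in $W$ with $e^{-|f|}(w-w_0)$. Since $|\na|f||\leq1$, we get
\begin{equation}\label{eqn: w}
\int_We^{-|f|}(|\na w|^2+w^2)\leq C\int_We^{-|f|}(|\na w_0|^2+w_0^2)\leq C\e_i .
\end{equation}
Testing $\Delta w\leq w$ with $\varphi^2/(w+\kappa)$ and letting $\kappa\to0$ gives
\[
\int_{\{w>0\}}|\na\log w|^2\varphi^2\leq4\|\na\varphi\|^2+2\|\varphi\|^2.
\]

Choose $L_i\to\infty$ with $e^{4L_i}\e_i\to0$, and put $l=L^{-1}\log(1/w)$. Define
\[
\chi^+=\min\{1,l\},\qquad\tilde\chi=\min\{1,(l-1)_+\},\qquad\CC=\{1\leq l\leq2\}.
\]
Then \eqref{eqn: form} holds for $\tilde\chi$. By \eqref{eqn: w}, $\tilde\chi$ satisfies (C2), and both $\CC$ and $\{\tilde\chi\neq\chi\}$ have locally vanishing volume. Hence (C3) and connectedness hold for $\tilde\chi$. So does (H2), since $\supp\tilde\chi\subset\{\chi>0\}$. For (H3), apply (H1) to $(\chi-\tilde\chi)\beta(f)$ with $\beta\in C_c^\infty$. We replace $\chi$ by $\tilde\chi$.
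\end{proof}

Applying (C1) to $\chi^+\varphi$, we obtain for \emph{all} Lipschitz $\varphi$
\begin{equation}\label{eqn: sob2}
\|\varphi\|^2_{L^{2^*}(\CC\cup\supp\chi)}\leq C\E(\varphi).
\end{equation}

Next, $Q$ is positive definite. Indeed, for $0\leq\beta\in C_c^\infty(\R^n)$, Stokes' theorem and (H1) give
\[
\int\chi\beta(f)\,du^1\wedge df^2\wedge\dots\wedge df^n\to q\int\beta .
\]
By Cauchy--Schwarz, $1\leq|q|\leq\theta\sqrt{Q^{11}}$, and the same holds after any rotation.

We now replace $f,u$ by $Q^{-1/2}f,\,Q^{-1/2}u$. This makes $Q$ the identity, preserves $q$, and replaces $\theta$ by $\theta\sqrt{\det Q}$. The map $f$ is now $C$-Lipschitz. In this normalization we must show that $\theta=1$.

Call a sequence of Lipschitz functions $\varphi_i$ \emph{admissible} if it vanishes outside $\{\chi>0,|f|<\rho\}$ for some fixed $\rho$, and $\|\na\varphi\|+\|\varphi\|_{L^{2^*}}\leq C$.

\begin{lemma}\label{lem: limit}
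Along a subsequence, an admissible sequence has a \emph{limit} $F\in W^{1,2}(\R^n)$ such that $\|\varphi-\chi\beta(f)\|^2\to\theta\|F-\beta\|^2$ for all $\beta\in C_c^\infty(\R^n)$. Moreover,
\begin{equation}\label{eqn: liminf}
\|\varphi\,du\|^2\to n\theta\|F\|^2,\qquad\liminf\|\na\varphi\|^2\geq\theta\|\na F\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Apply connectedness to $\frac2\pi\arctan\varphi$. Since $\varphi^2$ is equi-integrable, this gives $F\in L^2$ with the first property. By (H1),
\begin{equation}\label{eqn: replace}
\limsup\|(\varphi-\chi\beta(f))\,du\|\leq C\|F-\beta\| .
\end{equation}
Together with (H3), this gives the first part of \eqref{eqn: liminf}.

For the second part we may truncate, and so assume that $\varphi$ is uniformly bounded. Given $Y\in C_c^\infty(\R^n;\R^n)$, put $V=\chi Y^a(u)\na u^a$, summing over repeated indices. Then $\|V\|^2\to\theta\|Y\|^2$ by (H3), and
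\[
\int\la\na\varphi,V\ra=\int\la\na(\chi\varphi Y^a(u)),\na u^a\ra-\int\varphi Y^a(u)\la\na\chi,\na u^a\ra-\int\chi\varphi\,\partial_bY^a(u)\la\na u^a,\na u^b\ra .
\]
The first integral on the right tends to zero by (H2), and the second by (C2). The third tends to $\theta\int F\dv Y$ by \eqref{eqn: replace} and (H3). Since $|\na\varphi|^2\geq2\la\na\varphi,V\ra-|V|^2$, we get
\[
\liminf\|\na\varphi\|^2\geq\theta\int(-2F\dv Y-|Y|^2).
\]
Now take the supremum over $Y$.
\end{proof}

\subsection{Zero modes}\label{ss: modes}

Choose $K_i\to\infty$ so slowly that $K/L\to0$ and $K^{4n}\delta\to0$, where
\[
\delta=\delta_i=1/i+\vol(\CC\cap\{|f|<K+1\}).
\]
By the weak $L^1$ bound for the maximal function, all $y\in B_1$ outside a set of measure $C\sqrt\delta$ satisfy $\vol(\CC\cap\{|f-y|<\rho\})\leq\sqrt\delta\rho^n$ for every $\rho\leq K$. We choose such a $y_i$ that is also a regular value of $f$, lies outside $f(\CC)$, and has $N[\chi](y_i)=q$. Translating $f$ and $u$ by $y_i$ preserves the properties above, and gives
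\begin{equation}\label{eqn: generic}
0\notin f(\CC),\qquad N[\chi](0)=q,\qquad\vol(\CC\cap\{|f|<\rho\})\leq\sqrt\delta\rho^n\quad\text{for }\rho\leq K.
\end{equation}

We study the operators
\[
D_s=D_{(u,\,k_s+p)},\qquad k_s=K(1-\chi)+s,\qquad s\geq-K/2 .
\]
Note that $k_sp\geq0$, since $\chi=0$ wherever $p>0$.

\begin{lemma}\label{lem: sf}
For large $i$, the operator $D_{-K/2}$ is invertible, and the spectral flow of $D_s$ from $s=-K/2$ to all sufficiently large $s$ is $\pm q$.
\end{lemma}

\begin{proof}
Consider the potentials $H=(h,k+p)$ with
\[
h=m\big((1-t)f+tu\big),\qquad k=\sqrt m\,K(\tfrac12-\chi),
\]
where either $m=1$ and $t\in[0,1]$, or $t=0$ and $m\geq1$. They form a path starting at the potential of $D_{-K/2}$. We claim that $D_H$ is invertible along it.

Let $Y=\CC\cap\{|f|<K/\sqrt m\}$. Outside $Y$ we have $|h|^2+k^2\geq mK^2/4$. Put $\varphi=|\psi|$. By H\"older's inequality, \eqref{eqn: sob2} and \eqref{eqn: generic},
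\[
mK^2\int_Y\varphi^2\leq CmK^2\vol(Y)^{2/n}\E(\varphi)\leq CK^4\delta^{1/n}\E(\varphi)=o(1)\E(\varphi).
\]
We also have $|\na k|\leq m+K^2|\na\chi|^2$. So (H1) and \eqref{eqn: form} give
\[
\int\Big(|\na k|+\sum_a\lambda_a\Big)\varphi^2\leq Cm\|\varphi\|^2+o(1)\E(\varphi).
\]
All errors are uniform in $m$ and $t$. By \eqref{eqn: weitzenbock} and Kato's inequality,
\[
\|D_H\psi\|^2\geq(1-o(1))\E(\varphi)+m(K^2/4-C)\|\varphi\|^2 ,
\]
which proves the claim.

Now fix $i$, take $t=0$, and let $m\to\infty$. On $\CC$, the function $|f|$ is bounded below, so $|H|^2$ grows like $m^2$ while $|\na H|=O(m)$. Outside $\CC$ we have $|H|^2\geq mK^2/4$ and $\sum|\na H^a|\leq Cm+|\na p|$. Hence $H$ is eventually large. The preimage of the south pole under $H/|H|$ is $\{f=0,\chi=1\}$, so $\deg H=\pm q$.

At the other end, for large $s$ the potential $(u,k_s+p)$ is large and has degree zero. Lemma~\ref{lem: flow} completes the proof.
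\end{proof}

From now on, $\lambda_a$, $\ell$ and $\OO$ refer to $h=u$ in Lemma~\ref{lem: weitzenbock}, and $\Lambda=|du-\OO|$. Let $\Gamma(y)=(\theta\pi^{n/2})^{-1/2}e^{-|y|^2/2}$.

\begin{lemma}\label{lem: ground}
Let $s_i\geq-K_i/2$, and let $\psi_i$ be Lipschitz sections with $\|\psi\|=1$ and $\|D_s\psi\|\to0$. Then $s_i\to0$, $\|\na\psi\|\leq C$ and $\|\psi^\perp\|\to0$. Any two such sequences satisfy $\||\psi|-|\psi'|\|\to0$. For every $\rho$, on the set $\{\chi>0,|f|<\rho\}$ we have
\[
|\psi|-\Gamma(f)\to0\ \text{ in }L^2,\qquad\chi\Lambda\to0\ \text{ in }L^2,\qquad R_g\to0\ \text{ in measure}.
\]
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. By \eqref{eqn: form}, $\int|\na k_s||\psi|^2\leq CKL^{-1}\E(|\psi|)$. Together with (H1) and \eqref{eqn: weitzenbock}, this gives
\begin{equation}\label{eqn: apriori}
\int|\na\psi|^2+(P+1+|f|^2+k_s^2)|\psi|^2\leq C .
\end{equation}
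Hence the mass of $|\psi|^2$ on $\{|f|\geq\rho\}$ is at most $C/\rho^2$. Its mass on $\{\chi=0\}$ tends to zero, because $k_s\geq K/2$ there. Its mass on $\CC\cap\{|f|<\rho\}$ tends to zero by \eqref{eqn: sob2}.

Let $\eta_\rho:\R^n\to[0,1]$ be smooth, equal to $1$ on $B_\rho$, supported in $B_{2\rho}$, and satisfy $|\na\eta_\rho|\leq2/\rho$. Then $\varphi_\rho=\chi\eta_\rho(f)|\psi|$ is admissible, and
\[
\||\psi|-\varphi_\rho\|\leq C/\rho+o(1),\qquad\|\na\varphi_\rho\|\leq\|\na\psi\|+C/\rho+o(1).
\]
The limits of the $\varphi_\rho$ have the form $\eta_\rho F$ for a single function $F\geq0$ with $\theta\|F\|^2=1$. By (H1), $\|(|\psi|-\varphi_\rho)\,du\|\leq C/\rho+o(1)$. Applying Lemma~\ref{lem: limit} and letting $\rho\to\infty$, we obtain
\[
\int|du|^2|\psi|^2\to n,\qquad\liminf\int|\na\psi|^2+|u|^2|\psi|^2\geq\theta\int|\na F|^2+|y|^2F^2 .
\]
Now insert the identity
\[
\sum_a\lambda_a=\tfrac12(n+|du|^2)-\tfrac12\Lambda^2
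\]
into \eqref{eqn: weitzenbock}. Since $P\geq-o(1)$, we find
\begin{equation}\label{eqn: key}
\theta\int_{\R^n}\big(|\na F|^2+(|y|^2-n)F^2\big)+\limsup\int\big(|P|+k_s^2+\tfrac12\Lambda^2\big)|\psi|^2+2\lambda_1|\psi^\perp|^2\leq0 .
\end{equation}
The first integral equals $\int|\na F+yF|^2$. So both terms vanish and $F=\Gamma$. This proves the two statements about $|\psi|$.

Next, $s_i\to0$ because $k_s=s$ on $\{\chi=1\}$, which carries almost all the mass. We have $\psi^\perp\to0$ because $|\psi^\perp|^2\leq2\lambda_1|\psi^\perp|^2+4\Lambda^2|\psi|^2$. Since $P=R_g/4$ on $O$ and $\Gamma>0$, the scalar curvature tends to zero in measure. Finally $\Lambda\leq|du|+\sqrt n$, so \eqref{eqn: key} and \eqref{eqn: replace} give
\[
\|\Lambda\chi\eta_\rho(f)\Gamma(f)\|\leq\|\Lambda\varphi_\rho\|+\|\Lambda(\varphi_\rho-\chi\eta_\rho(f)\Gamma(f))\|\to0 .\qedhere
\]
\end{proof}

\subsection{Conclusion}\label{ss: conclusion}

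\begin{proof}[Proof of Proposition~\ref{prop: rigidity}]
\emph{Step 1: $|q|=1$.} By Lemma~\ref{lem: ground}, there are $\kappa_i\to0$ such that $D_s$ is invertible whenever $|s|\geq\kappa_i$ and $s\geq-K/2$. By Lemma~\ref{lem: sf}, the spectral flow over $[-\kappa_i,\kappa_i]$ is $\pm q$. Since $D_s=D_0+s\sigma_{n+1}$, the eigenvalues are $1$-Lipschitz in $s$. So $D_0$ has at least $|q|$ eigenvalues in $[-\kappa_i,\kappa_i]$. In particular there is a sequence $\psi$ as in Lemma~\ref{lem: ground}, and we fix one.

If $|q|\geq2$, there are orthonormal eigensections $\psi_1,\psi_2$ with eigenvalues in this range. Lemma~\ref{lem: ground} applies to both, and to $(\psi_1+z\psi_2)/\sqrt2$ for $z\in\{1,\sqrt{-1}\}$. The pointwise norms of these four sections agree asymptotically in $L^2$. By polarization, $\int|\la\psi_1,\psi_2\ra|\to0$. But both sections are asymptotically contained in the line $\ell$, so
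\[
\int|\la\psi_1,\psi_2\ra|=\int|\psi_1||\psi_2|+o(1)\to1 .
\]
This contradiction shows that $|q|=1$.

\emph{Step 2: $\theta=1$.} With $\alpha$ as in Lemma~\ref{lem: weitzenbock}, put
\[
\omega=\alpha/\max\{|\psi|^2,\kappa\},\qquad\kappa=\tfrac12\inf_{B_2}\Gamma^2 .
\]
Then $|\omega|\leq C$ and $\|\na\omega\|\leq C$. By \eqref{eqn: bilinear} and Lemma~\ref{lem: ground}, $\omega-\OO\to0$ in measure on $\{\chi>0,|f|<2\}$. Hence $\chi(\omega-du)\to0$ in $L^2$ on this set.

Write $\omega^1\wedge\dots\wedge\omega^n=\det\omega\,d\vol$. The sequence $\chi\eta_1(f)\det\omega$ is admissible, and its limit has absolute value $1$ on $B_1$. Being in $W^{1,2}$, the limit is constant on $B_1$. For $\beta\in C_c^\infty(B_1)$, put
\[
I_j=\int\chi\beta(f)\,df^1\wedge\dots\wedge df^j\wedge\omega^{j+1}\wedge\dots\wedge\omega^n .
\]
Then $I_0\to\pm\theta\int\beta$ and $I_n\to q\int\beta$. In $I_{j-1}$ we may replace $\omega^j$ by $du^j$ at a cost $o(1)$, since the other factors are bounded. By Stokes' theorem, we may then replace $du^j$ by $df^j$ at a cost of at most
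\[
C\sup|u-f|\int_{\{\chi>0,\,|f|<1\}}(1+|\na\chi|+|\na\omega|)\to0 .
\]
Thus $I_{j-1}-I_j\to0$ for each $j$, and $\theta=|q|=1$.

\emph{Step 3: The volume measure.} Put $G^{ab}=\la\na u^a,\na u^b\ra$. Since $\chi\Lambda\to0$ in $L^2$, we have $\chi^2|G-I|\to0$ in $L^1(\{|f|<\rho\})$ for every $\rho$. Let $\zeta=\chi^2\eta_3(f)$ and $\nu=u_*(\zeta\vol)$. By Step 2, $\nu\weak\eta_3\,dy$. For $\gamma\in C_c^\infty(\R^n)$,
\[
\int\partial_a\gamma\,d\nu=\int\la\na(\zeta\gamma(u)),\na u^a\ra-\int\gamma(u)\la\na\zeta,\na u^a\ra+\int\zeta\,\partial_b\gamma(u)(\delta^{ab}-G^{ab}).
\]
Use (H2) in the first term on the right. The coefficients of $\partial_b\gamma(u)$ are then $\zeta\la\na u^b,X^a\ra$ and $\zeta(\delta^{ab}-G^{ab})$, which tend to zero in $L^1$. The coefficient of $\gamma(u)$ is bounded in $L^1$. By Lemma~\ref{lem: allard}, $\nu\to\eta_3\,dy$ in total variation.

Now use $u$ and the cutoff $(2\chi-1)_+$ in Definition~\ref{def: ball}, so that $\Om=\{\chi>\frac12,|u|<2\}$. For large $i$, (E1) follows from Lemma~\ref{lem: ground}, (E2) from Step 3 and (C2), (E3) from (H2), and (E4) from (C2).
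\end{proof}

Applied to the cell of Proposition~\ref{prop: existence}, this gives $\e$-Euclidean balls of radius $r_i\in[1/i,\e]$ in the counterexamples. The contradiction proves Theorem~\ref{thm: local}, and with it Theorem~\ref{thm: main}.

\section{Decomposition and limit spaces}

\subsection{The thick--thin decomposition}

\begin{proof}[Proof of Theorem~\ref{thm: decomposition}]
Constants in this proof may depend on $n,A,\e$. Fix a small $\e'<\e$. By a \emph{family} we mean a finite disjoint family $\F$ of $\e'$-Euclidean balls with radii $r_j\leq\e'$. By (E2) and (E4), each has volume at least $\omega_nr_j^n/2$, so $\sum r_j^n\leq 2A/\omega_n$. Put
\[
\Xi_\F=\max_j\ \min\{1,2\chi_j\}\cdot\min\big\{1,\big(1+\e'-|u_j|/r_j\big)_+/\e'\big\},
\]
with $\Xi_\emptyset=0$. Then $\Xi_\F=1$ on $\bigcup\F$. By (E2) and (E4), we can fix $\e'$ so that
\[
\vol\big(\{\Xi_\F>0\}\setminus\textstyle\bigcup\F\big)\leq\e/20 .
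\]
If all radii are at least $\rho$, then (E1) and (E4) give $\|\na\Xi_\F\|\leq C/\rho$.

We claim that every family $\F$ with radii at least $\rho$ extends to a family, with radii bounded below in terms of $\rho$, whose complement either satisfies \eqref{eqn: thin} or has volume smaller by at least $\e/20$. Starting from the empty family, a bounded number of applications of the claim proves the theorem.

Let $\F'\supset\F$ be a family with radii at least $\rho'$ that has neither property. It suffices to add balls to $\F'$ whose radii are bounded below in terms of $\rho,\rho'$, and whose total volume is bounded below in terms of $\rho$ \emph{alone}. Indeed, this step can then be repeated only a bounded number of times.

Let $\pi^0$ and $\pi=(\pi^1,\dots,\pi^n)$ violate \eqref{eqn: thin} for $\F'$. Define $J$ and $N[\cdot]$ using $\pi$, and note that $|J|\leq1$. Put $\phi=(1-\Xi_\F)\pi^0$ and $\phi'=(1-\Xi_{\F'})\pi^0$. Then
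\[
\Big|\int\phi'J\Big|\geq\frac{19\e}{20},\qquad\int|\phi-\phi'|\leq\frac\e{10},\qquad\|N[\phi]\|_{L^{n/(n-1)}}\leq C(\rho),
\]
the last by \eqref{eqn: BV} and the Sobolev inequality in $\R^n$.

Choose $r=r(\rho')\leq1$ with $r\|\na\phi'\|\leq1$. Let $\{\beta_z\}_{z\in\Z^n}$ be a $C/r$-Lipschitz partition of unity subordinate to the cubes $Q_z=rz+(-r,r)^n$. Put
\[
v_z=\int_{\pi^{-1}(Q_z)}(1+r^2|\na\phi'|^2),\qquad I_z=\Big|\int\beta_z(\pi)\phi'J\Big|\leq v_z .
\]
Then $\sum v_z\leq C$ and $\sum I_z\geq19\e/20$. We discard three groups of cubes, each contributing at most $\e/5$ to $\sum I_z$.
\begin{enumerate}
\item The cubes with $v_z>\Theta r^n$ cover a set of measure at most $C/\Theta$. They contribute at most $\e/10+C(\rho)\Theta^{-1/n}$. We choose $\Theta=\Theta(\rho)$ large.
\item The function $N[\beta_z(\pi)\phi']$ vanishes outside a set of measure $v_z$, and its total variation is at most $Cv_z/r$. So $I_z\leq C(v_z/r^n)^{1/n}v_z$. We discard the cubes with $v_z<c_1r^n$, for a small constant $c_1$.
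\item At most $C/(c_1r^n)$ cubes remain. We discard those with $I_z<c_2r^n$, for a small constant $c_2$.
\end{enumerate}
The surviving cubes contribute at least $\e/4$, so there are at least $\e/(4\Theta r^n)$ of them. A proportion $2^{-n}$ of these are pairwise disjoint.

For each such cube, apply Theorem~\ref{thm: main}, with $\e'$, to the metric $r^{-2}g$, the function $\beta_z(\pi)\phi'$ and the map $(\pi-rz)/(r\sqrt n)$. The constants in \eqref{eqn: current} depend only on $\rho$. We obtain an $\e'$-Euclidean ball of radius at least $c(\rho)r$ in $\pi^{-1}(Q_z)\cap\{\Xi_{\F'}<1\}$. These balls are disjoint from each other and from $\F'$, and their total volume is bounded below in terms of $\rho$.
\end{proof}

\subsection{Locally contractible manifolds}

\begin{proof}[Proof of Theorem~\ref{thm: LLC}]
The hypotheses imply $\vol(B(x,r))\geq cr^n$ for $r\leq1$, and a weak $1$-Poincar\'e inequality, with constants depending on $n$ and $A$; see \cite{Sem96} and \cite[Corollaries 1.2 and 1.6]{BMW23}. The weak $(2,2)$-Poincar\'e inequality and \eqref{eqn: sobolev} follow \cite{HK00}.

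\emph{Step 1: Every small ball contains a Euclidean ball.} Fix $B(x,s)$ with $s\leq s_0(n,A)$, and rescale so that $s=1$. The ball $B(x,2)$ is contractible in $M$, hence spin. We construct the functions in \eqref{eqn: current} by a nerve argument, in the manner of \cite{Sem96}.

Take a maximal $\kappa_0$-separated set $\{x_j\}$, with $\kappa_0=\kappa_0(n,A)$ small. Let $\{t_j\}$ be a $C$-Lipschitz partition of unity subordinate to the balls $B(x_j,2\kappa_0)$. It defines a map $t$ from $M$ to the nerve of this cover. Working skeleton by skeleton, local contractibility gives a continuous map $G$ from the nerve to $M$ that sends vertices to the $x_j$ and simplices to sets of diameter $O(\kappa_0)$. Moreover $G\circ t$ is homotopic to the identity.

The generator of $H^n(M;\Z)$ is represented by a cocycle that vanishes on singular simplices missing $x$. Its pull-back under $G$ is an integral simplicial cocycle that pairs nontrivially with $t_*[M]$. It is supported on simplices with vertices in $B(x,\frac12)$. The integral cocycles with this support form the kernel of an integer matrix of bounded size and bounded entries, so they are generated by cocycles with bounded coefficients. One of these generators has a nonzero integer pairing with $t_*[M]$. Writing this pairing as the integral of a Whitney form, we find indices with $x_{j_0}\in B(x,\frac12)$ and
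\[
\Big|\int t_{j_0}\,dt_{j_1}\wedge\dots\wedge dt_{j_n}\Big|\geq c(n,A).
\]
By Theorem~\ref{thm: local}, for every $\e'$, the ball $B(x,s)$ contains an $\e'$-Euclidean ball of radius between $\rho(n,A,\e')s$ and $s$.

\emph{Step 2: Passing to a geodesic ball.} Rescale this Euclidean ball to radius $1$. The function $\zeta=\chi(1-|u|)_+$ has $\|\na\zeta\|\leq C$, and $\zeta\geq\frac12$ on a set of volume at least $c$. Cover $M$ by balls of small radius $\kappa$ whose dilates have bounded overlap. By the Poincar\'e inequality,
\[
\sum_B\int_B|\zeta-\zeta_B|^2\leq C\kappa^2,
\]
where $\zeta_B$ is the mean on $B$. So the balls with $\zeta_B\geq\frac14$ have total volume at least $c/2$. One of them, say $B$, has $\fint_B|\zeta-\zeta_B|^2\leq C\kappa^2$, and hence $\vol(B\cap\{\zeta=0\})\leq C\kappa^2\vol(B)$.

Put $\xi=\chi\min\{1,(2-|u|)_+\}$ and $E=B\cap\{\xi\neq1\}$. With $\vartheta=\kappa^2+\e'\kappa^{-n}$, conditions (E1) and (E4) give
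\begin{equation}\label{eqn: E}
\vol(E)+\int_{E\cap\Om}(|du|^2+|\na\chi|^2)\leq C\vartheta\vol(B).
\end{equation}
Let $v$ be harmonic on $B$ with $\varphi=\xi u-v\in W^{1,2}_0(B)$. Then $|\varphi|\leq C$ by the maximum principle, and
\[
\|d\varphi\|^2=\int\la d(\xi u),d\varphi\ra=\int\la du,d(\xi\varphi)\ra-\int\varphi\cdot\la du,d\xi\ra+\int u\cdot\la d\xi,d\varphi\ra .
\]
By (E3) and \eqref{eqn: E}, $\|d\varphi\|^2\leq C\vartheta\vol(B)$. Together with (E1) and \eqref{eqn: E}, this shows that $B$ is $C\sqrt\vartheta$-regular when $\vartheta\leq1$. Choose first $\kappa$ and then $\e'$ small. We conclude that, for some $\rho=\rho(n,A,\e)<1$, every ball of radius $s\leq s_0$ contains an $\e$-regular ball of radius at least $\rho s$.

\emph{Step 3: Porosity.} Let $N_s$ be the open $s$-neighborhood of $S_r$, and suppose $r/\rho\leq s\leq s_0$. Take a maximal $2s$-separated subset of $S_r$. The balls of radius $s$ about its points are disjoint, and those of radius $3s$ cover $N_s$. Each ball of radius $s$ contains an $\e$-regular ball of radius at least $\rho s\geq r$, which misses $S_r$. The concentric half of this regular ball lies in $N_s\setminus N_{\rho s/2}$. Hence
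\[
\vol(N_{\rho s/2})\leq(1-c)\vol(N_s).
\]
Iterating this inequality proves the theorem.
\end{proof}

\subsection{Limits of bi-Lipschitz metrics}

\begin{proof}[Proof of Theorem~\ref{thm: limit}]
In local coordinates $y$, put $\theta_i=\sqrt{\det g_i}$ and $a_i=\theta_ig_i^{-1}$. Along a subsequence, $\theta_i$ converges weakly-$*$ to a function $\theta$, and $a_i$ $H$-converges to a symmetric, uniformly elliptic matrix field $a$; see \cite{JKO94}. The Dirichlet energies $\Gamma$-converge to the energy with coefficients $a$. The formula $g_\infty^{-1}=a/\theta$ defines a measurable metric on $M$. Both assertions follow once we show that $\theta=\sqrt{\det g_\infty}$, that is,
\begin{equation}\label{eqn: det}
\theta\sqrt{\det(a/\theta)}=1\quad\text{a.e.}
\end{equation}

Let $y_0$ be a Lebesgue point of $\theta$ and $a$, and let $O$ be a small coordinate ball about it. Let $f_i$ be the coordinate map, scaled to be $1$-Lipschitz. As in the reduction to \eqref{eqn: P}, we may regard $O$ as a subset of a closed spin manifold. The Sobolev inequality on $O$ follows from the bi-Lipschitz bound.

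Zoom at $y_0$ by $r_i\to0$. $H$-convergence is metrizable on bounded domains and is implied by $L^1$ convergence. So if $r_i\to0$ slowly, the rescaled $a_i$ locally $H$-converge to the constant $a(y_0)$, and the rescaled $\theta_i$ converge weakly to $\theta(y_0)$.

For $\rho_i\to\infty$, let $\chi=\min\{1,(2-|f|/\rho_i)_+\}$ on $O$ and $\chi=0$ elsewhere. Let $u$ be harmonic on $O\cap\{|f|<3\rho_i\}$ and equal to $f$ elsewhere. If $\rho_i\to\infty$ slowly, $H$-convergence and De Giorgi's estimate up to the boundary give $\sup|u-f|\to0$.

These data form a cell, which is connected by Rellich's theorem. Testing $\Delta u=0$ with $(u-f)\varphi^2$ gives (H1), and (H2) is trivial. The div--curl lemma gives (H3) with $Q=a(y_0)/\theta(y_0)$. Proposition~\ref{prop: rigidity} now yields \eqref{eqn: det} at $y_0$. Convergence of eigenvalues follows from (1), (2) and the min-max principle.
\end{proof}

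\end{document}
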